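# The spin of prime ideals in every degree, and Selmer jumps at one prime

Claude

*Autonomous unpublished manuscript*

**Abstract.** Friedlander, Iwaniec, Mazur and Rubin proved that the spin of prime ideals is equidistributed in cyclic cubic fields, and in higher degree under a conjecture on short character sums. We remove the conjecture. Our result holds for every number field, every automorphism of order at least 3, and every power residue symbol. As an application, we find how often Mazur's Eisenstein Hecke algebra has rank one for $p=3$ and, using a Selmer group criterion of Schaefer and Stubley, for $p=5$. We also obtain a density theorem for 2-Selmer ranks of prime twists of elliptic curves.

## 1. Introduction

Schaefer and Stubley [SS] study Selmer groups that depend on one prime $N$. Their key idea is that such a group jumps exactly when a global class ramified at $N$ satisfies a self-dual local condition at $N$. Reciprocity then decides this condition by a power residue of a global $N$-unit. They build that unit from Gauss sums. In the case $p=5$ of Theorem B we use instead a generator $\pi$ of a prime above $N$, which expresses the jump through the *spins* $(\pi/\sigma\pi)$. Our main subject is the equidistribution of spins in fields of degree greater than 3, which was an open problem.

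### Previous results

Friedlander, Iwaniec, Mazur and Rubin [FIMR] treated the quadratic spin for a generator $\sigma$ of the Galois group of a totally real cyclic field of degree $n\ge3$ whose totally positive units are squares. They proved equidistribution under their Conjecture $C_n$, which asserts cancellation in character sums modulo $q$ over all intervals of length $q^{1/n}$. This is known for $n=3$ by Burgess's bound, and is open for $n\ge4$.

Koymans and Milovic [KM2] treated Galois fields and joint spins, and Fischer and Uttenthal [FU] a cubic spin, all under conjectures of the same kind. Unconditional results exist for special symbols in fields of small degree, for example [KM1, Mk, KU].

### New results

Let $K$ be a number field of degree $n$ containing $\mu_m$, where $m\ge2$, and let $\mathcal O$ be its ring of integers. Let $f$ be a positive multiple of $m^3$, and let $\rho\in\mathcal O$ be prime to $f$. Write $\mathcal C(f,\rho)$ for the narrow ray class of integral ideals having a totally positive generator $\alpha\equiv\rho\pmod f$. For $\sigma\in\operatorname{Aut}K$ put
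$$\operatorname{spin}_\sigma((\alpha))=\Big(\frac{\alpha}{\sigma\alpha}\Big)_m\in\mu_m\cup\{0\}.$$
This does not depend on the choice of such a generator (§2).

**Theorem A.** *Suppose $\sigma^2\ne1$. There is $\delta=\delta(n)>0$ such that for every nontrivial character $\omega$ of $\mu_m$, extended by $\omega(0)=0$,*
$$\sum_{\substack{\mathfrak p\in\mathcal C(f,\rho)\\ \mathrm N\mathfrak p\le x}}\omega(\operatorname{spin}_\sigma\mathfrak p)\ll_{K,f}x^{1-\delta}.$$

In particular, Theorems 1.1 and 1.2 of [FIMR] hold unconditionally in every degree, with a different power saving.

For a prime $N$, let $g_p(N)$ be the $\mathbf Z_p$-rank of the $p$-Eisenstein completion of the cuspidal Hecke algebra of weight 2 and level $\Gamma_0(N)$. Mazur [Ma, p. 140] asked what can be said about $g_p(N)$. Merel [Me], Calegari–Emerton [CE] and Wake–Wang-Erickson [WWE] gave criteria for $g_p(N)=1$. For $p\ge5$, [WWE] raise the question of its distribution, and their heuristic gives $g_p(N)\ge2$ with probability $1/p$. To my knowledge this density was not known for any odd $p$.

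**Theorem B.** *Let $(p,m)=(3,9)$ or $(5,5)$. For some $\delta>0$,*
$$\#\{N\le x\text{ prime}:N\equiv1\ (\mathrm{mod}\ m),\ g_p(N)\ge2\}=\frac1p\,\pi(x;m,1)+O(x^{1-\delta}).$$
*Moreover, the 3-class group of $\mathbf Q(\sqrt{-3},N^{1/3})$ is noncyclic for exactly one third of the primes $N\equiv1\pmod 9$.*

The distribution of that class group for $N\equiv4,7\pmod9$ is studied in [AGKNS].

**Theorem C.** *Let $E:y^2=h(x)$, where $h\in\mathbf Z[x]$ is a monic irreducible cubic of discriminant $D_E$. Let $K=\mathbf Q(E[2])$ and $f=16|D_E|$. Among the primes $\ell\nmid f$ that split completely in the narrow ray class field of $K$ modulo $f$, the difference*
$$\dim\operatorname{Sel}_2(E^{(\ell)})-\dim\operatorname{Sel}_2(E)$$
*takes each of the values $0$ and $2$ with density $1/2$.*

Theorem C extends [FIMR, §10] from cyclic cubic 2-division fields to the generic case, where the Galois group is $S_3$.

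We do not treat joint spins. For this reason Theorem B does not cover $p\ge7$.

### The analytic idea

Let $k$ be the fixed field of $\sigma$. On a line $\alpha+\mathcal O_k\gamma$, the spin is a character to the modulus $\alpha\,\sigma\gamma-\gamma\,\sigma\alpha$. The argument of [FIMR] takes $\gamma=1$ and needs cancellation on almost every line.

We use only lines whose modulus has a large smooth divisor. On these, the $q$-van der Corput method of Heath-Brown [HB] and Graham–Ringrose [GR] applies. We then show that, as the direction $\gamma$ varies, these lines cover almost all of a large box evenly.

## 2. Notation and reciprocity

Fix a $\mathbf Z$-basis of $\mathcal O$, identify $K\otimes\mathbf R$ with $\mathbf R^n$, and let $|\cdot|$ be the sup norm. Do the same for subfields. We write $\mathrm N$ for the absolute norm, $\alpha\succ0$ for total positivity, and $\mathbb E$ for an average. Put $e(y)=e^{2\pi iy}$, and let $\|y\|$ be the distance from $y$ to $\mathbf Z$.

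In a fixed field of degree $r$, an ideal $\mathfrak a$ has a basis of vectors of size $O(\mathrm N\mathfrak a^{1/r})$. If it has a generator, or a totally positive generator, then it has one of that size.

For $0\neq a\in\mathcal O$, let $a^\flat$ be the part of the ideal $(a)$ prime to $m$.

**Lemma 1.** *Let $a,b\in\mathcal O$ be nonzero, with $b\succ0$ prime to $m$. Then*
$$(a/b)_m=c(a,b)\,(b/a^\flat)_m,\qquad c(a,b)\in\mu_m .$$
*For fixed $a$, the factor $c(a,b)$ depends only on $b\bmod f$. For $a$ prime to $m$, it depends only on $a$ and $b$ modulo $f$. It equals $1$ if $a$ or $b$ is $1\bmod f$.*

*Proof.* Let $c(a,b)$ be the product of the Hilbert symbols at the places above $m$. For coprime $a,b$ the formula is Hilbert reciprocity [Ne, VI.8]. Otherwise both sides vanish. For $v\mid m$, Hensel's lemma shows that $1+m^3\mathcal O_v$ consists of $m$th powers, which gives the remaining claims. ∎

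In particular $(u/\sigma\alpha)_m=1$ for a unit $u\equiv1\pmod f$, so the spin is well defined. We write
$$[a/b]=\omega\big((a/b)_m\big),\qquad s(\alpha)=[\alpha/\sigma\alpha].$$

## 3. Two analytic lemmas

Throughout §§3–4, $X$ is large.

**Lemma 2.** *Fix a number field $k$ of degree $r$, an integer $J\geq1$ and $C\ge1$. Suppose that:*

- *$\mathfrak q$ is a prime of $k$ of residue characteristic $>X^{1/10}$, with $\mathrm N\mathfrak q\le X^{6r/5}$;*
- *$\chi$ is a nontrivial multiplicative character modulo $\mathfrak q$, with $\chi(0)=0$;*
- *for $1\le j\le J$, the function $\psi_j:\mathcal O_k\to\mathbf C$ is bounded by $1$ and periodic modulo an ideal $\mathfrak a_j$, with $\mathfrak q\nmid\mathfrak a_j$ and $\mathrm N\mathfrak a_j\le X^{2r/3}$.*

*Then for every $b\in\mathcal O_k$ and every convex $\Omega\subset[-CX,CX]^r$,*
$$S:=\sum_{t\in\Omega\cap\mathcal O_k}\chi(t+b)\prod_{j=1}^J\psi_j(t)\ll_{k,J,C}X^{\,r-2^{-J}/20}.$$

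*Proof.* **Completion.** Suppose $R:\mathcal O_k/\mathfrak q\to\mathbf C$ is bounded by 1, and its complete sums against all additive characters are $O(\mathrm N\mathfrak q^{1/2})$. We claim that for convex $\Omega'\subset[-CX,CX]^r$,
$$\sum_{t\in\Omega'\cap\mathcal O_k}R(t)\ll X^{r-1/20}.\tag{1}$$

Let $W=X^{9/10}$. Convolve $1_{\Omega'}$ with $W^{-r}\phi(\cdot/W)$, where $\phi\ge0$ is a fixed smooth bump function of integral 1. By convexity this changes the sum by $O(X^{r-1}W)$. Poisson summation bounds the smoothed sum by
$$\ll X^r\,\mathrm N\mathfrak q^{-1/2}\sum_{\xi\in\mathfrak q^*}|\hat\phi(W\xi)|\ll X^r\,\mathrm N\mathfrak q^{-1/2}\big(1+\mathrm N\mathfrak q/W^r\big).$$
Here we used that nonzero vectors of the dual lattice $\mathfrak q^*$ have size $\gg\mathrm N\mathfrak q^{-1/r}$. Since $X^{1/10}<\mathrm N\mathfrak q\le X^{6r/5}$, this proves (1).

**Differencing.** From a short basis of $\mathfrak a_j$, choose $a_j\in\mathfrak a_j\setminus\mathfrak q$ with $|a_j|\ll X^{2/3}$. Put $H=\lfloor X^{1/10}\rfloor$ and $\partial_yu(t)=u(t+y)\overline{u(t)}$.

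Let $u$ be supported in $[-CX,CX]^r$, and let $\psi$ be bounded by 1 with period $a_j$. Then $\sum_tu(t)\psi(t)=\sum_t\psi(t)\,\mathbb E_{1\le h\le H}u(t+ha_j)$. By Cauchy–Schwarz,
$$\Big|X^{-r}\sum_tu(t)\psi(t)\Big|^2\ll\frac1H\sum_{|h|<H}\Big|X^{-r}\sum_t\partial_{ha_j}u(t)\Big|.$$
Differencing preserves periods, and replaces a convex cutoff by a smaller convex one. Applying this inequality for $j=1,\dots,J$, together with Hölder's inequality, gives
$$|X^{-r}S|^{2^J}\ll H^{-J}\sum_{|h_1|,\dots,|h_J|<H}\Big|X^{-r}\sum_{t\in\Omega_{\mathbf h}\cap\mathcal O_k}R_{\mathbf h}(t)\Big|.$$
Here $\Omega_{\mathbf h}\subset\Omega$ is convex and $R_{\mathbf h}=\partial_{h_1a_1}\cdots\partial_{h_Ja_J}\chi(\cdot+b)$.

The residue characteristic exceeds $H$. So for all but $O(H^{J-1})$ tuples $\mathbf h$, no nonempty subsum of the $h_ja_j$ lies in $\mathfrak q$. For these tuples $R_{\mathbf h}(t)=\chi(P(t))$, where $P$ is a polynomial with at most $2^J$ distinct roots and a simple root at $-b$. Weil's bound shows that every additively twisted complete sum of $R_{\mathbf h}$ is at most $2^J\mathrm N\mathfrak q^{1/2}$.

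Hence (1) gives $|X^{-r}S|^{2^J}\ll H^{-1}+X^{-1/20}$, as required. ∎

The next lemma is the covering principle.

**Lemma 3.** *Let $G$ be an integer with $2\le G\le X^{1/4}$, and let $\Gamma\subset\mathbf Z^n\cap[-G,G]^n$ satisfy $|\Gamma|\gg G^n/\log X$. For each $\gamma\in\Gamma$ let $g_\gamma:\mathbf Z^n\to\mathbf C$ be invariant under translation by $\gamma$. Suppose that $|g_\gamma|\le B$ on $[-2X,2X]^n$, and that*
$$\Big|\sum_{\alpha\in\mathcal B,\ \alpha\equiv a\ (q)}g_\gamma(\alpha)\Big|\le T$$
*for all axis-parallel boxes $\mathcal B\subset[-2X,2X]^n$, all $q\le(2G)^n$ and all $a\in\mathbf Z^n$. Then*
$$\sum_{|\alpha|\le X}\big|\mathbb E_{\gamma\in\Gamma}\,g_\gamma(\alpha)\big|\ll BX^n\Big(\frac{\log X}G\Big)^{1/2}+G^{n^2+5n}\,T.$$

*Proof.* The left side equals $\mathbb E_\gamma\sum_\alpha\Phi(\alpha)g_\gamma(\alpha)$ for some $\Phi$ supported in $[-X,X]^n$ with $|\Phi|\le1$.

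Let $u_\gamma=g_\gamma1_{[-2X,2X]^n}$ and $L=\lfloor X/G\rfloor$. On the support of $\Phi$ we have $g_\gamma(\alpha)=\mathbb E_{1\le t\le L}u_\gamma(\alpha+t\gamma)$. So the left side equals
$$\mathbb E_\gamma\int_{(\mathbf R/\mathbf Z)^n}\hat\Phi(-\theta)\,\hat u_\gamma(\theta)\,F(\gamma\cdot\theta)\,d\theta,\qquad F(y)=\mathbb E_{1\le t\le L}\,e(ty).$$
Call $\theta$ *major* if for every $j$ there is $1\le q_j\le2G$ with $\|q_j\theta_j\|\le G^2/X$.

The major set has measure $O(G^{3n}X^{-n})$. For major $\theta$, split the sum $\hat u_\gamma(\theta)$ into classes modulo $q=\prod q_j$ and sum by parts in each coordinate. This gives $\hat u_\gamma(\theta)\ll q^nG^{2n}T\ll G^{n^2+2n}T$. Since $\hat\Phi\ll X^n$, the major set contributes $O(G^{n^2+5n}T)$.

Now suppose that the condition fails at the index $j$. Once the other coordinates of $\gamma$ are fixed, at most one $\gamma_j\in[-G,G]$ satisfies $\|\gamma\cdot\theta\|\le G^2/(2X)$. For every other $\gamma_j$ we have $F(\gamma\cdot\theta)\ll X/(LG^2)\ll1/G$. Therefore
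$$\mathbb E_\gamma|F(\gamma\cdot\theta)|^2\ll(\log X)/G .$$
By Cauchy–Schwarz and Parseval, these $\theta$ contribute $O\big(BX^n(\log X/G)^{1/2}\big)$. ∎

## 4. Sums of spins over integers

Let $k=K^\sigma$, $r=[k:\mathbf Q]$ and $d=n-r$. Since $\sigma$ has order at least 3, we have $n\ge3$ and $d\ge2$. Put
$$\eta=\frac{2^{-3n-5}}{20},\qquad\kappa=\frac\eta{2n}\le\frac1{60n^3},\qquad G=\lfloor X^\kappa\rfloor .$$
Implied constants may depend on $K$ and $f$.

**Proposition 4.** *Uniformly for convex $\Omega\subset[-X,X]^n$, positive multiples $q$ of $f$, and $\nu\equiv\rho\pmod f$,*
$$\sum_{\substack{\alpha\in\Omega\cap\mathcal O,\ \alpha\succ0\\ \alpha\equiv\nu\ (q)}}s(\alpha)\ll X^{n-\kappa/3}.$$

The rest of this section is the proof. The bound is trivial for $q>X^{1/20}$, so assume $q\le X^{1/20}$.

### Step 1. Directions and moduli

Let $\Gamma$ be the set of $\gamma\in\mathcal O$ such that $|\gamma|\le G$ and $\mathrm N\gamma$ is a prime number at least $G^{n-1}$. The prime ideal theorem for the principal class gives $|\Gamma|\gg G^n/\log X$. For $\gamma\in\Gamma$ we have $m<\mathrm N\gamma<X^{1/10}$ and $|\gamma^{-1}|\ll G^{n-1}/\mathrm N\gamma\le1$. Define
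$$\Delta_\gamma(\alpha)=\alpha\,\sigma\gamma-\gamma\,\sigma\alpha .$$
This map is $k$-linear with kernel $k\gamma$, so $\Delta_\gamma(\mathcal O)$ has rank $d$.

Let $\mathcal P$ be the set of primes in $(X^{1/10},2X^{1/10}]$ that split completely in $K$. For $p\in\mathcal P$, use the coordinates $(\alpha_{\mathfrak p})_{\mathfrak p\mid p}$ on $\mathcal O\otimes\mathbf Z_p=\mathbf Z_p^n$. Then
$$\Delta_\gamma(\alpha)_{\mathfrak p}=\gamma_{\sigma^{-1}\mathfrak p}\,\alpha_{\mathfrak p}-\gamma_{\mathfrak p}\,\alpha_{\sigma^{-1}\mathfrak p},\tag{2}$$
and both coefficients are units.

The group $\langle\sigma\rangle$ acts freely on the primes above $p$, and $\sigma^2\ne1$. So the $n$ pairs $\{\mathfrak p,\sigma^{-1}\mathfrak p\}$ are distinct two-element sets. Hence the forms (2) are nonzero and pairwise linearly independent modulo $p$.

If $p^2\mid\mathrm N\Delta_\gamma(\alpha)$, then two of these forms vanish modulo $p$, or one vanishes modulo $p^2$. This happens for a proportion $O(p^{-2})$ of the classes $\alpha\bmod p^2$. Thus
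$$\#\{|\alpha|\le X:\ p^2\mid\mathrm N\Delta_\gamma(\alpha)\text{ for some }p\in\mathcal P\}\ll X^{n-1/10}.\tag{3}$$

### Step 2. Weights supported on good lines

Let $\mathcal D$ be the set of products of $10d-1$ prime ideals lying above distinct members of $\mathcal P$. Put $D=X^{d-1/10}$. Every $\mathfrak d\in\mathcal D$ has $\mathrm N\mathfrak d\asymp D$, and $|\mathcal D|\gg D(\log X)^{-10d}$ by Chebotarev's theorem. A nonzero element of $\mathcal O$ of size $O(GX)$ has $O(1)$ prime factors above $\mathcal P$, and hence $O(1)$ divisors in $\mathcal D$.

By (2), the lattice
$$\Lambda_{\gamma,\mathfrak d}=\{\alpha\in\mathcal O:\Delta_\gamma(\alpha)\in\mathfrak d\}$$
has index $\mathrm N\mathfrak d$ in $\mathcal O$.

Define $Y$ by $Y^d=DX^{-1/(20d)}$. Let $\mathcal D_\gamma$ be the set of $\mathfrak d\in\mathcal D$ for which every $\alpha\in\Lambda_{\gamma,\mathfrak d}$ with $|\alpha|\le Y$ lies in $k\gamma$.

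On $|\alpha|\le Y$, the values of $\Delta_\gamma$ are integer points of size $O(GY)$ in a $d$-dimensional subspace. There are $O((GY)^d)$ such points. Hence
$$|\mathcal D\setminus\mathcal D_\gamma|\ll G^dDX^{-1/(20d)},$$
and so $|\mathcal D_\gamma|\ge|\mathcal D|/2$.

For $\mathfrak d\in\mathcal D_\gamma$, the successive minima of $\Lambda_{\gamma,\mathfrak d}$ satisfy $\lambda_1\ge1$ and $\lambda_{r+1}\ge Y$. Minkowski's second theorem gives
$$\lambda_n\ll D/Y^{d-1}=YX^{1/(20d)}\le X^{1-1/(20d)}\le X^{1-1/(20n)}.\tag{4}$$

Set $w_\gamma(\alpha)=0$ if $\Delta_\gamma(\alpha)=0$, and otherwise set
$$w_\gamma(\alpha)=\frac1{|\mathcal D_\gamma|}\sum_{\mathfrak d\in\mathcal D_\gamma,\ \mathfrak d\mid\Delta_\gamma(\alpha)}\mathrm N\mathfrak d .$$
This function is constant on cosets of $\mathcal O_k\gamma$. It is $O((\log X)^{10d})$ for $|\alpha|\le2X$.

We check the remaining hypothesis of Lemma 3 for $g_\gamma=w_\gamma-1$. Let $q'\le(2G)^n$ and $\mathfrak d\in\mathcal D_\gamma$. Then $q'$ is prime to $\mathrm N\mathfrak d$, so a residue class modulo $q'$ meets $\Lambda_{\gamma,\mathfrak d}$ in a coset of $q'\Lambda_{\gamma,\mathfrak d}$. That lattice has a fundamental domain of diameter $O(q'\lambda_n)$, which is $O(X)$ by (4). The number of points of the coset in a box $\mathcal B\subset[-2X,2X]^n$ is therefore
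$$\frac{\operatorname{vol}\mathcal B+O(X^{n-1}q'\lambda_n)}{q'^{\,n}\,\mathrm N\mathfrak d}.$$

Multiply by $\mathrm N\mathfrak d$ and average over $\mathcal D_\gamma$. Removing the $O(X^r)$ points of $k\gamma$ costs $O(DX^r)=O(X^{n-1/10})$. The residue class itself has $q'^{-n}\operatorname{vol}\mathcal B+O(X^{n-1})$ points in $\mathcal B$. So the hypothesis holds with $T\ll X^{n-1/(20n)}$.

Since $n^2+5n+1\le3n^2$ and $G^{3n^2}\le X^{1/(20n)}$, Lemma 3 gives
$$\sum_{|\alpha|\le X}\big|\mathbb E_{\gamma\in\Gamma}\,w_\gamma(\alpha)-1\big|\ll X^{n-\kappa/3}.$$
It therefore suffices to prove Proposition 4 with $s(\alpha)w_\gamma(\alpha)$ in place of $s(\alpha)$, uniformly in $\gamma\in\Gamma$.

### Step 3. The spin on a line

Fix $\gamma$, and split the sum into *lines* $\alpha+\mathcal O_k\gamma$. Both $\Delta=\Delta_\gamma(\alpha)$ and $\alpha\bmod\gamma$ are constant on a line.

Discard the lines with $\gamma\mid\alpha$, and those with $p^2\mid\mathrm N\Delta$ for some $p\in\mathcal P$. By (3) they contribute
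$$\ll(X^n/G+X^{n-1/10})(\log X)^{10d}\ll X^{n-\kappa/3}.$$

Take a remaining line that meets $[-X,X]^n$ and has $w_\gamma\ne0$. Choose its base point $\alpha$ with $|\alpha|\le X$. Let $z=\alpha+t\gamma$ satisfy the summation conditions, and put $y=\sigma z=\sigma\alpha+t\,\sigma\gamma$. Then $z\,\sigma\gamma\equiv\Delta\pmod y$, so
$$s(z)\,[\sigma\gamma/y]=[\Delta/y].$$

We have $y\succ0$ and $y\equiv\sigma\rho\pmod f$. By Lemma 1, $[\sigma\gamma/y]$ is a fixed root of unity times $[y/\sigma\gamma]=[\sigma\alpha/\sigma\gamma]$. This is nonzero and independent of $t$. Applying Lemma 1 also to $[\Delta/y]$ gives
$$s(\alpha+t\gamma)=c\,\big[(\sigma\alpha+t\,\sigma\gamma)/\Delta^\flat\big]=c\prod_{\mathfrak q\mid\mathfrak N}\psi_{\mathfrak q}(t),\qquad\mathfrak N=(\mathrm N_{K/k}\Delta).$$
Here $|c|=1$ and $c$ is independent of $t$. The factor $\psi_{\mathfrak q}$ collects the primes of $\Delta^\flat$ above the prime $\mathfrak q$ of $k$. It is bounded by 1 and periodic modulo $\mathfrak q$.

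### Step 4. Cancellation on the line

Since $w_\gamma\ne0$, we can write $(\Delta)=\mathfrak d\mathfrak e$ with $\mathfrak d\in\mathcal D$. Then $\mathrm N\mathfrak e\ll(GX)^n/D=G^nX^{r+1/10}$, so $\mathrm N\mathfrak e\le X^{6r/5}$.

Put $Z=X^{2r/3}$. The prime factors of $\mathfrak d$ have norm at most $2X^{1/10}\le Z$. So $\mathfrak N$ has at most one prime factor of norm $>Z$, counted with multiplicity, and its norm is at most $X^{6r/5}$.

If such a factor exists, call it $\mathfrak q_0$. Otherwise let $\mathfrak q_0$ be the prime of $k$ below any prime factor of $\mathfrak d$. In both cases $\mathfrak q_0$ has residue characteristic $>X^{1/10}$ and divides $\mathfrak N$ exactly once. In the second case this uses that $p^2\nmid\mathrm N\Delta$ for $p\in\mathcal P$.

Hence exactly one prime $\mathfrak p\mid\Delta$ lies above $\mathfrak q_0$. It divides $\Delta$ once, does not divide $m\,\sigma\gamma$, and satisfies $\mathcal O/\mathfrak p=\mathcal O_k/\mathfrak q_0$. It follows that
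$$\psi_{\mathfrak q_0}(t)=c'\chi(t+b)$$
with $|c'|=1$, $b\in\mathcal O_k$, and $\chi$ a nontrivial character modulo $\mathfrak q_0$.

The other primes dividing $\mathfrak N$ have norm at most $Z$. Starting from this list of primes, repeatedly merge two ideals of norm at most $Z^{1/2}$ into their product. We end with ideals of norm at most $Z$, of which at most one has norm $\le Z^{1/2}$. Since $Z^{1/2}\ge X^{1/3}$ and $\mathrm N\Delta\le X^{n+1}$, there are at most $3n+4$ of them. Group the factors $\psi_{\mathfrak q}$ accordingly.

The condition $\alpha+t\gamma\equiv\nu\pmod q$ is one more periodic factor. Its modulus $q\mathcal O_k$ is prime to $\mathfrak q_0$ and has norm at most $Z$. The conditions $\alpha+t\gamma\in\Omega$ and $\alpha+t\gamma\succ0$ define a convex set of $t$. On it $|t|\ll X$, because $|\gamma^{-1}|\ll1$.

Lemma 2 with $J=3n+5$ now bounds the sum of $s$ along the line by $O(X^{r-\eta})$.

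A line meeting $[-X,X]^n$ has $\gg(X/G)^r$ points in $[-2X,2X]^n$, so there are $O(X^{n-r}G^r)$ such lines. The total is
$$\ll X^{n-\eta}G^r(\log X)^{10d}\ll X^{n-\kappa/3}.$$
This proves Proposition 4. ∎

## 5. Proof of Theorem A

This section follows the method of [FIMR]. We use their Proposition 5.2, a consequence of Vaughan's identity that holds in any number field.

> Let $a_{\mathfrak n}$ be indexed by the nonzero ideals, with $|a_{\mathfrak n}|\le1$, and let $\theta_1,\theta_2>0$. Suppose that
> $$\sum_{\mathrm N\mathfrak n\le x,\ \mathfrak b\mid\mathfrak n}a_{\mathfrak n}\ll x^{1-\theta_1}\tag{I}$$
> uniformly in $\mathfrak b$, and that
> $$\sum_{\mathrm N\mathfrak m\le M_1}\ \sum_{\mathrm N\mathfrak n\le M_2}u_{\mathfrak m}v_{\mathfrak n}a_{\mathfrak{mn}}\ll_\varepsilon(M_1M_2)^{1+\varepsilon}\min(M_1,M_2)^{-\theta_2}\tag{II}$$
> uniformly for $|u_{\mathfrak m}|,|v_{\mathfrak n}|\le1$. Then $\sum_{\mathrm N\mathfrak p\le x}a_{\mathfrak p}\ll x^{1-\delta}$ for some $\delta=\delta(\theta_1,\theta_2)>0$.

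Choose two lists of representatives for the narrow class group. Take them to be unramified primes of degree one, lying above pairwise distinct rational primes not dividing $m$. Note that an unramified prime of degree one has trivial stabilizer in $\langle\sigma\rangle$.

We may assume that $f$ is divisible by the norms of these primes and by the discriminant of $K$. Indeed, enlarging $f$ only removes finitely many primes and splits $\mathcal C=\mathcal C(f,\rho)$ into finitely many ray classes, with the same spin.

Put $a_{\mathfrak n}=\omega(\operatorname{spin}_\sigma\mathfrak n)$ for $\mathfrak n\in\mathcal C$, and $a_{\mathfrak n}=0$ otherwise.

### Proof of (I)

The totally positive units congruent to $1$ modulo $f$ act on the totally positive part of $(K\otimes\mathbf R)^\times$. This action has a fundamental domain whose part of norm at most $x$ is $x^{1/n}\mathcal F$, with $\mathcal F$ bounded and of Lipschitz boundary [La, VI §3]. The sum in (I) is the sum of $s(\alpha)$ over $\alpha\in\mathfrak b\cap x^{1/n}\mathcal F$ with $\alpha\equiv\rho\pmod f$.

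Choose $X\asymp x^{1/n}$ so that this region lies in $[-X,X]^n$, and let $R=\lceil X^{\kappa/(6n+3)}\rceil$. If $\mathrm N\mathfrak b>R$, the sum is trivially $O(x/R)$.

Otherwise cut $[-X,X]^n$ into $R^n$ equal cubes. Those meeting the boundary of the region contain $O(X^n/R)$ lattice points in total. In each interior cube, split the sum into $O(R^n)$ classes modulo $f\,\mathrm N\mathfrak b$ and apply Proposition 4. The total is
$$\ll X^n/R+R^{2n}X^{n-\kappa/3}\ll x/R .$$
So (I) holds with $\theta_1=\kappa/(6n^2+3n)$.

### Proof of (II)

By symmetry assume $M_1\ge M_2$. We may take $\mathfrak m$ and $\mathfrak n$ prime to $f$ and in fixed, mutually inverse narrow classes. With $\mathfrak A$ from the first list and $\mathfrak B$ from the second, write
$$\mathfrak m\mathfrak A=(\alpha),\qquad\mathfrak n\mathfrak B=(\beta),\qquad\mathfrak{AB}=(c),$$
where $\alpha,\beta,c\succ0$, $|\alpha|\ll M_1^{1/n}$ and $|\beta|\ll M_2^{1/n}$. We choose one generator for each ideal.

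Split the sum so that $\alpha$ and $\beta$ are fixed modulo $f^2$. Since $c\mid f$, the generator $\nu=\alpha\beta/c$ of $\mathfrak{mn}$ is then fixed modulo $f$. Either no product $\mathfrak{mn}$ lies in $\mathcal C$, or we can change $c$ by a totally positive unit so that $\nu\equiv\rho\pmod f$ throughout. In the latter case, expanding $s(c\nu)=s(\alpha\beta)$ gives
$$s(\nu)\cdot s(c)\,[\nu/\sigma c]\,[c/\sigma\nu]=s(\alpha)\,s(\beta)\,[\alpha/\sigma\beta]\,[\beta/\sigma\alpha].$$

The factor multiplying $s(\nu)$ is a constant root of unity, by Lemma 1 and because $c$ is prime to $\sigma c$. Lemma 1 also shows that $[\beta/\sigma\alpha]$ is a constant times $[\sigma\alpha/\beta]$. So it suffices to bound
$$\Sigma=\sum_{\alpha,\beta}u_\alpha v_\beta\Psi_\beta(\alpha),\qquad\Psi_\beta(\xi)=[\xi/\sigma\beta]\,[\sigma\xi/\beta],$$
with $|u_\alpha|,|v_\beta|\le1$. The function $\Psi_\beta$ is completely multiplicative and periodic modulo $\mathrm N\beta$.

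Apply Hölder's inequality in $\beta$ with exponent $3n$, and expand the $3n$th power of the sum over $\alpha$. This gives
$$|\Sigma|^{3n}\ll M_2^{3n-1}\Big|\sum_{|\xi|\le CM_1^3}u'_\xi\sum_\beta\epsilon_\beta\Psi_\beta(\xi)\Big|,$$
where $C$ is a constant, $|\epsilon_\beta|\le1$, and $u'_\xi\ll M_1^\varepsilon$ by the divisor bound. By Cauchy–Schwarz,
$$|\Sigma|^{6n}\ll M_2^{6n-2}M_1^{3n+\varepsilon}\sum_{\beta,\beta'}\Big|\sum_{|\xi|\le CM_1^3}\Psi_\beta(\xi)\overline{\Psi_{\beta'}(\xi)}\Big|.$$

Let $Q=\mathrm N(\beta\beta')\ll M_2^2$. Suppose that some prime $p\nmid f$ divides $Q$ exactly once, and let $\mathfrak p\mid\beta\beta'$ lie above it. The component of $\Psi_\beta\overline{\Psi_{\beta'}}$ at $p$ is $[\xi/\sigma\mathfrak p][\sigma\xi/\mathfrak p]$ or its conjugate. This is a product of nontrivial characters modulo the distinct primes $\sigma\mathfrak p$ and $\sigma^{-1}\mathfrak p$. So the complete sum modulo $Q$ vanishes, and the inner sum is
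$$\ll QM_1^{3n-3}\ll M_1^{3n}/M_2 .$$

If there is no such $p$, then $Q$ is a squarefull number times a divisor of $f$. There are $O(M_2^{1+\varepsilon})$ such pairs $(\beta,\beta')$, and we bound their sums trivially.

Altogether $|\Sigma|^{6n}\ll(M_1M_2)^{6n+\varepsilon}/M_2$. This is (II) with $\theta_2=1/(6n)$, and Theorem A follows. ∎

## 6. The Eisenstein rank: proof of Theorem B

Let $m$ be an odd prime power and $K=\mathbf Q(\zeta_m)$, and let $\sigma_a$ send $\zeta_m$ to $\zeta_m^a$. Take $f=m^3$. Let $\mathfrak n=(\pi)$ be a principal prime above a prime $N\equiv1\pmod m$. For $a\ne1$ in $(\mathbf Z/m)^\times$, define $s_a\in\mathbf Z/m$ by
$$(\sigma_a\pi/\pi)_m=\zeta_m^{s_a}.$$

Write $\doteq$ for equality up to an additive constant that depends only on $\pi\bmod f$. Applying $\sigma_a$ to $(\sigma_a^{-1}\pi/\pi)_m$ gives $(\pi/\sigma_a\pi)_m$. So Lemma 1 yields
$$a\,s_{1/a}\doteq s_a,\qquad\text{and in particular}\quad s_{-1}\doteq0.\tag{5}$$

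If $a^2\ne1$, Theorem A and Lemma 1 show that $s_a$ is equidistributed in $\mathbf Z/m$ on the degree-one primes of each class $\mathcal C(f,\rho)$, with error $O(x^{1-\delta})$. Here we take $\pi\equiv\rho\pmod f$.

For $m=5$ and $m=9$ the field $K$ is totally complex of class number one. So these classes contain all primes not dividing $f$. Each $N$ corresponds to exactly $\varphi(m)$ of these primes.

### The case $p=5$

We recall what we need from [SS, Theorems 1.2.2 and 2.3.5, §§5.1–5.2]. Let $p\ge5$ be regular and $N\equiv1\pmod p$. The classes in $H^1(G_{\mathbf Q},\mathbf F_p(-1))$ that are unramified outside $N$ form a line, and a generator $c$ is ramified at $N$. Locally at $N$, the class $c$ is a character $\psi_N:\mathbf Q_N^\times\to\mathbf F_p$. The following are equivalent:

1. the Selmer group $H^1_\Sigma(\mathbf F_p(-1))$ of [SS] is nonzero;
2. $\psi_N(N)=0$;
3. $\prod_{j=1}^{(N-1)/2}j^j$ is a $p$th power modulo $N$.

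By Merel's theorem [Me], reproved in [WWE], the third condition is equivalent to $g_p(N)\ge2$.

**Proposition 5.** *Let $m=p\ge5$ be regular and $\mathfrak n=(\pi)$. Then $g_p(N)\ge2$ if and only if $\sum_{a=2}^{p-1}(1-a)s_a=0$.*

*Proof.* The restriction of $c$ to $G_K$ is an idele class character $\psi$, unramified outside $N$, with $\psi(\sigma_az)=a^{-1}\psi(z)$. Identify $K_{\mathfrak n}$ with $\mathbf Q_N$. The component of $\psi$ at $\sigma_a^{-1}\mathfrak n$ sends $\pi$ to $a\,\psi_N(\sigma_a\pi)$.

Since $\psi$ kills the principal idele $\pi$, we get $\sum_aa\,\psi_N(\sigma_a\pi)=0$. Also $N=\prod_a\sigma_a\pi$. Subtracting,
$$\psi_N(N)=\sum_{a=2}^{p-1}(1-a)\,\psi_N(\sigma_a\pi).$$
Each $\sigma_a\pi$ in this sum is a unit at $\mathfrak n$. On units, the ramified character $\psi_N$ is a nonzero multiple of the logarithm of the $p$th power residue symbol. ∎

For $p=5$, (5) gives $s_3\doteq3s_2$ and $s_4\doteq0$. Hence
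$$\sum_a(1-a)s_a=-s_2-2s_3-3s_4\doteq3s_2 .$$
As $s_2$ is equidistributed, this sum vanishes for one fifth of the primes in each ray class. This proves Theorem B for $p=5$.

### The case $p=3$

Let $N\equiv1\pmod9$ and $A=\big(\frac{N-1}3\big)!$. By Merel and Calegari–Emerton [CE, Theorems 1.2 and 1.3, and the discussion after Corollary 1.6], the following are equivalent:

1. $g_3(N)\ge2$;
2. the 3-class group of $\mathbf Q(\sqrt{-3},N^{1/3})$ is noncyclic;
3. $A$ is a cube modulo $N$.

Write $N=\varpi\bar\varpi$ in $\mathbf Z[\zeta_3]$ with $\varpi\equiv\pm1\pmod3$. Jacobi's classical congruence states that $A^3(\varpi+\bar\varpi)\equiv\pm1\pmod N$. So $\bar\varpi$ is always a cube modulo $\varpi$, and it is a ninth power exactly when $A$ is a cube. (Compare [CE, Theorem 1.3(i)].)

Take $m=9$. We may choose $\varpi=u\cdot\pi\cdot\sigma_4\pi\cdot\sigma_7\pi$, where $u$ is a cube root of unity determined by $\pi\bmod3$. Write $(\bar\varpi/\pi)_9=\zeta_9^{\,j}$. By Lemma 1 and (5),
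$$j\doteq s_8+s_5+s_2\doteq3s_5 .$$
We always have $j\in3\mathbf Z/9\mathbf Z$, and $s_5$ is equidistributed. So $j=0$ for one third of the primes in each ray class. This completes the proof of Theorem B. ∎

**Remark.** The argument also confirms the numerical prediction of [SS, Appendix A.1]: among primes $N\equiv1\pmod 5$, the class group of $\mathbf Q(N^{1/5})$ has 5-rank $1,2,3$ with densities $\frac45,\frac4{25},\frac1{25}$.

Indeed, by [SS, Theorem 1.1.3] the rank is at least 2 exactly when $g_5(N)\ge2$. It is 3 exactly when, in addition, the unit $(\sqrt5-1)/2$ is a fifth power modulo $N$. This last condition has density $1/5$ by Chebotarev's theorem. By Lemma 1 it depends only on the ray class of $\mathfrak n$, and we proved equidistribution within each ray class.

## 7. Prime twists: proof of Theorem C

We again construct the global classes ramified at one prime and test them against the local condition there. For related descriptions of Selmer groups by spins, see [FIMR, §10] and [Sm].

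Let $V=E[2]$ and $\mathcal G=\operatorname{Gal}(K/\mathbf Q)$, and let $\sigma\in\mathcal G$ have order 3. Let $K_f$ be the ray class field in the theorem. Elements congruent to $1$ modulo $f$ are local squares at all primes dividing $2D_E$. So $K_f$ contains every quadratic extension of $K$ that is unramified outside $2D_E\infty$.

For $\ell$ as in the theorem, write $\ell=\prod_{g\in\mathcal G}g\pi$ with $\pi\succ0$ and $\pi\equiv1\pmod f$. For $g\ne1$, define $s_g\in\mathbf F_2$ by $(g\pi/\pi)_2=(-1)^{s_g}$. Identify $K_{(\pi)}$ with $\mathbf Q_\ell$, so that $H^1(\mathbf Q_\ell,V)=\mathbf Q_\ell^\times\otimes V$.

**Local conditions.** The prime $\ell$ is a square at every place dividing $2D_E\infty$. So $\operatorname{Sel}_2(E)$ and $\operatorname{Sel}_2(E^{(\ell)})$ are defined in $H^1(\mathbf Q,V)$ by the same conditions away from $\ell$.

At $\ell$, the condition for $E$ is the unramified one. Every class in $\operatorname{Sel}_2(E)$ is in fact trivial at $\ell$, because it becomes trivial over $K_f$.

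The condition for $E^{(\ell)}$ at $\ell$ has dimension 2. The differences $e_i-e_j$ of the roots of $h$ are squares in $K_f$, and hence in $\mathbf Q_\ell$. So the descent map $(x-\ell e_i)_i$ sends the points of order 2 to $(1,\ell,\ell)$, $(\ell,1,\ell)$ and $(\ell,\ell,1)$. The condition is therefore $\ell\otimes V$.

**Global classes.** For $v\in V$ put $c_v=\operatorname{cor}_{K/\mathbf Q}(\pi\otimes v)$. This class is trivial at the places dividing $2D_E\infty$ and is unramified outside $\ell$. At $\ell$ it equals
$$\sum_{g\in\mathcal G}g\pi\otimes gv=\ell\otimes v+\sum_{g\ne1}g\pi\otimes(g-1)v .$$
The last sum is unramified. So the $c_v$ map isomorphically onto $H^1(\mathbf Q_\ell,V)/H^1_{\rm ur}$. The Selmer group with no condition at $\ell$ is thus $\operatorname{Sel}_2(E)\oplus\{c_v:v\in V\}$. Imposing the condition $\ell\otimes V$ gives
$$\dim\operatorname{Sel}_2(E^{(\ell)})=\dim\operatorname{Sel}_2(E)+\dim\ker\Big(\sum_{g\ne1}s_g(g-1):V\to V\Big).\tag{6}$$

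**Involutions.** Let $\tau\in\mathcal G$ be an involution, so that $K=K^\tau(\sqrt{D_E})$. We show that $s_\tau=0$. Put
$$t=\frac{\pi+\tau\pi}2,\qquad y=\sqrt{D_E}\cdot\frac{\pi-\tau\pi}2 .$$
Both are integers of $K^\tau$. We have $t\equiv1\pmod{8D_E}$, the element $t$ is prime to $\pi\,\tau\pi$, and $D_E\,\pi\,\tau\pi\equiv-y^2\pmod t$. By Lemma 1 and the compatibility of residue symbols with norms,
$$\Big(\frac{\tau\pi}\pi\Big)_K=\Big(\frac{2t}\pi\Big)_K=\Big(\frac\pi t\Big)_K=\Big(\frac{\pi\,\tau\pi}t\Big)_{K^\tau}=\Big(\frac{-D_E}t\Big)_{K^\tau}.$$
The last symbol is 1 by Hilbert reciprocity. Indeed, $t$ is a square at the primes dividing $2D_E$. At the real places, either $-D_E>0$, or $K$ is totally real and $t\succ0$.

**Conclusion.** Lemma 1 gives $s_{\sigma^{-1}}=s_\sigma$, and $(\sigma-1)+(\sigma^2-1)$ acts as the identity on $V$. So the operator in (6) is the scalar $s_\sigma$. The Selmer rank rises by 2 if $s_\sigma=0$, and is unchanged otherwise.

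By Lemma 1, $(-1)^{s_\sigma}=\operatorname{spin}_\sigma((\pi))$. Theorem A, with $m=2$ and $\rho=1$, shows that each case has density $1/2$. ∎
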